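\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ar}{\alpha_{\mathrm r}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\whp}{w.h.p.}

\begin{document}

\title[The exact rigidity threshold of random $k$-SAT]{Warning Propagation on a typical solution:\\ the exact rigidity threshold of random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A variable is frozen in a satisfying assignment if no sequence of small changes through satisfying assignments alters its value. For every sufficiently large $k$ we determine the exact clause density at which a uniformly random solution of a random $k$-SAT formula freezes. Below this density Warning Propagation erases the whole solution and only $o(n)$ variables are frozen. Above it most variables are frozen, even against changes of linear size. The threshold is the one predicted by the cavity method. Exact results of this kind were known for symmetric problems such as graph colouring, where a typical solution can be replaced by a planted one. For $k$-SAT this replacement is not available, and we analyse Warning Propagation on the random solution itself.
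\hfill[MSc: 05C80, 60C05, 68Q87]
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and contributions}
Random constraint satisfaction problems are expected to pass through several phase transitions before they become unsatisfiable~\cite{KMRSZ}. One of these concerns how much room a typical solution has to move. At low densities nearly every variable can be changed after a few local adjustments. The cavity method predicts that this stops abruptly at the \emph{rigidity threshold}, where most variables become frozen~\cite{MRS,Semerjian}. This transition, also called the freezing threshold, has been proposed as an explanation for the failure of simple search algorithms; see~\cite{MR}.

Frozen variables are detected by an instance of Warning Propagation known as whitening. Cooley, Lee and Ravelomanana~\cite{CLR} studied the convergence of Warning Propagation on multi-type random graphs and named freezing as an intended application. They require the graph to be essentially uniform given its types and degrees. In symmetric problems one can arrange this by passing to a planted solution, which is how the exact thresholds for graph colouring and not-all-equal satisfiability were found~\cite{Molloy,MR}.

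Random $k$-SAT, the central example of the subject, is not covered by this approach. A random solution tends to agree with the majority sign of each variable, and even its local statistics differ from those of a planted solution. Given the solution, a formula is weighted by the reciprocal of its number of solutions, which is a global quantity.

In this paper we determine the rigidity threshold of random $k$-SAT exactly for all large $k$. We also compute the proportion of frozen variables and show that a bounded number of rounds of Warning Propagation identifies them.

\subsection{Random formula model}
Let $V$ be a set of $n$ variables with values $\pm1$. A \emph{random $\ell$-clause} consists of $\ell$ distinct uniformly random variables with independent uniform signs. Let $\Phi$ be a list of $\Po(\alpha n)$ independent random $k$-clauses and let $Z(\Phi)$ be its number of solutions. We put
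\[
d=k\alpha,\qquad \gamma=d/2^k,\qquad \alpha_0=2^k/7 .
\]
Let $\sigma$ be a uniformly random solution of $\Phi$. Statements about the pair $(\Phi,\sigma)$ are conditional on $Z(\Phi)>0$. We use the following definition from~\cite{Molloy,MR}.

\begin{definition}
A variable $v$ is \emph{$\ell$-frozen} if it has the same value throughout every sequence of solutions that starts at $\sigma$ and in which consecutive solutions differ on at most $\ell$ variables.
\end{definition}

\subsection{Warning Propagation}
If a clause has exactly one true literal under $\sigma$, we call the variable of that literal its \emph{head} and the set of the other $k-1$ variables its \emph{tail}. Initially every variable is warned. In each round, a clause warns its head if its whole tail was warned in the previous round. Thus the sets of warned variables are
\[
U_0=V,\qquad U_{t+1}=\{v:\ v\text{ is the head of a clause whose tail lies in }U_t\}.
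\]
They decrease to a set $U_\infty$, the \emph{core}.

The prediction is stated in terms of an operator on laws $Q$ on $(0,1)\times[0,1]$. Let $A^+,A^-$ be disjoint index sets of independent $\Po(d/2)$ sizes, and let $(p_{ai},r_{ai})$ be independent samples from $Q$. For $\theta\in[0,1]$ put $u_a=\prod_{i=1}^{k-1}p_{ai}$, $\omega_a=\prod_{i=1}^{k-1}p_{ai}r_{ai}$ and
\begin{equation}\label{eq:op}
\hat p=\frac{\prod_{a\in A^-}(1-u_a)}{\prod_{a\in A^-}(1-u_a)+\prod_{a\in A^+}(1-u_a)},\qquad
\hat r=1-\prod_{a\in A^+}(1-\theta\omega_a).
\end{equation}
Let $\WP_{\alpha,\theta}(Q)$ be the law of $(\hat p,\hat r)$. Here $p$ is the probability that a variable takes a given value, and $r$ is the conditional probability that it is then warned. The parameter $\theta$ is the probability that a clause is allowed to send warnings.

The first coordinate of~\eqref{eq:op} is the Belief Propagation recursion. For large $k$ and $\alpha\le\alpha_0$, its iterates started from $p=1/2$ converge to a law $\nu_\alpha$ (Lemma~\ref{lem:nu}). Define
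\[
\rho_\theta(\alpha)=\lim_{t\to\infty}2\int pr\;\mathrm d\,\WP^t_{\alpha,\theta}(\nu_\alpha\otimes\delta_1),\qquad
\rho(\alpha)=\rho_1(\alpha),\qquad
\ar=\inf\{\alpha\le\alpha_0:\rho(\alpha)>0\}.
\]
Finally, let
\[
\gamma_k=\min_{x>0}\frac{x}{(1-e^{-x})^{k-1}}=\ln k+\ln\ln k+1+o_k(1).
\]

\subsection{Main results}

\begin{theorem}\label{thm:main}
For all sufficiently large $k$ we have $(1-0.9^k)\gamma_k\le k2^{-k}\ar\le\gamma_k$, and the following hold.
\begin{enumerate}
\item[(i)] If $\alpha<\ar$, then \whp\ the core is empty and only $o(n)$ variables are $1$-frozen.
\item[(ii)] If $\alpha>\ar$, then there is $\beta>0$ such that \whp\ at least $0.9n$ variables are $\beta n$-frozen.
\end{enumerate}
\end{theorem}

The second theorem identifies the frozen variables. We write $\rho(\alpha-)$ for the left limit of $\rho$.

\begin{theorem}\label{thm:fraction}
For all sufficiently large $k$ the function $\rho$ is non-decreasing on $(0,\alpha_0]$. For every $\alpha\le\alpha_0$ and $\delta>0$ there are $\beta>0$ and $t$ such that \whp
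\begin{enumerate}
\item[(i)] at least $(\rho(\alpha-)-\delta)n$ variables belong to the core and are $\beta n$-frozen;
\item[(ii)] $|U_t|\le(\rho(\alpha)+\delta)n$, and only $o(n)$ variables outside $U_t$ are $1$-frozen.
\end{enumerate}
\end{theorem}

Thus for all but countably many $\alpha\le\alpha_0$ and any $1\le\ell=o(n)$, there are $\rho(\alpha)n+o(n)$ variables that are $\ell$-frozen \whp\ Up to $o(n)$ exceptions they form the core, and Warning Propagation converges rapidly in the sense of~\cite{CLR}.

\subsection{Discussion and related work}
The description of the rigidity threshold by a recursion on the tree is due to Semerjian~\cite{Semerjian}; see also Montanari, Ricci-Tersenghi and Semerjian~\cite{MRS}. It concerns typical solutions. The larger density at which \emph{all} solutions freeze is a different threshold~\cite{BDSZ}, which we do not consider.

Cores of $k$-SAT solutions were studied by Maneva, Mossel and Wainwright~\cite{MMW}. Achlioptas and Ricci-Tersenghi~\cite{ART} proved that they are non-empty close to the satisfiability threshold for large $k$. Achlioptas and Coja-Oghlan~\cite{ACO} showed that typical solutions have rigid variables from density $(1+o_k(1))2^k\ln k/k$. Coja-Oghlan and Pachon-Pinzon~\cite{CPP} showed that most variables can be changed locally up to $(1-o_k(1))2^k\ln k/k$. Both papers compare $(\Phi,\sigma)$ with the planted model at the cost of a factor $e^{\Omega(n)}$. To our knowledge even the existence of a sharp threshold was open. Exact thresholds are known for linear equations~\cite{AM,IKKM}, for colourings~\cite{Molloy} and for a class of symmetric Boolean problems~\cite{MR}.

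Our proof needs the local limit of $(\Phi,\sigma)$, and hence the asymptotic independence of distant variables known as replica symmetry. Results of this kind were proved at high temperature or in the Gibbs uniqueness regime~\cite{CCG,MS,Talagrand}, and for $\alpha\le2^k/\mathrm{poly}(k)$~\cite{CLWYY}. See~\cite{HLY,WYYZ} for recent work on sampling and connectivity. Coja-Oghlan, M\"uller and Ravelomanana~\cite{CMR} analysed Belief Propagation at much higher densities, at positive temperature and assuming replica symmetry. We give a self-contained proof of the statement that we need.

Several ideas are borrowed. Belief Propagation was shown to contract near $1/2$ in~\cite{CMR,DSS}. Induction on the number of variables is the method of~\cite{Talagrand}, and the pinning argument comes from~\cite{CKPZ,Montanari,RT}. Flippable sets and their reduction to chains appear in~\cite{Molloy,MR}. From~\cite{CLR} we take the plan of fixing the outcome of finitely many rounds, resampling edges consistently with it, and showing that later changes spread subcritically. We do not use the theorem of that paper.

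\subsection{Proof outline}
We first determine the local limit. We measure how much the value of one variable reveals about many others, in Hellinger distance. The Poincar\'e inequality shows that this quantity contracts when a variable is removed. Taking a supremum over formulas with boundedly many extra clauses closes the recursion, in spite of the hard constraints.

Next we study the tree. More clauses create more warnings, but they also change the law of the solution, so monotonicity is not automatic. We show that any increase in $\alpha$ compensates for some thinning $\theta<1$ of the warnings.

The local limit describes only finitely many rounds, and cannot by itself exclude a later collapse. We therefore choose a thinning at which $\rho_\theta$ is differentiable. A finite derivative bounds the expected number of pivotal clauses, and the clauses that were thinned out then make the spread of changes subcritical. This works arbitrarily close to $\ar$ and requires no stability computation. Finally, the weight $1/Z(\Phi)$ is rarely sensitive to a single clause. This leaves enough randomness to show that no set of intermediate size can be flipped.

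\subsection{Paper overview}
Section~\ref{sec:pre} constructs the tree model. Section~\ref{sec:alt} compares $(\Phi,\sigma)$ with the planted model and states the local limit, which is proved in Section~\ref{sec:local}. Section~\ref{sec:mono} analyses the threshold on the tree. Section~\ref{sec:sub} establishes subcriticality, and Section~\ref{sec:apply} proves the two theorems.

\section{Prerequisites}\label{sec:pre}

Unless stated otherwise, $\alpha\le\alpha_0$ and $k$ is large. In particular $\gamma\le k/7$ and
\begin{equation}\label{eq:small}
10^3\,d\,k^2\,3^{2-k}\le1/2 .
\end{equation}

\subsection{Basic tools}
We use four facts about a Poisson process $\Pi$ of finite intensity $\lambda$, all of which can be found in~\cite{LP}. Let $F$ be bounded and put $D_xF=F(\Pi+x)-F(\Pi)$.
\begin{itemize}
\item \emph{Poincar\'e inequality:} $\Var F\le\E\int(D_xF)^2\,\mathrm d\lambda(x)$.
\item \emph{Perturbation formula:} if $\lambda_t=(1-t)\lambda_0+t\lambda_1$, then $\frac{\mathrm d}{\mathrm dt}\E_tF=\int\E_t[D_xF]\,\mathrm d(\lambda_1-\lambda_0)(x)$.
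\item \emph{Harris inequality:} bounded increasing functions of $\Pi$ have non-negative covariance.
\item \emph{Mecke formula:} $\E\sum_{x\in\Pi}G(x,\Pi)=\int\E\, G(x,\Pi+x)\,\mathrm d\lambda(x)$ for $G\ge0$, and likewise for tuples of distinct points.
\end{itemize}

Call a random $p\in[0,1]$ \emph{balanced} if $p$ and $1-p$ have the same law and $\E p^2\le1/3$. Symmetry and Chebyshev's inequality then give
\begin{equation}\label{eq:tail}
\pr(p>0.9)\le1/3 .
\end{equation}
If $(p_i,p_i')$, $i<k$, are i.i.d.\ pairs with both coordinates balanced, then telescoping and Cauchy--Schwarz give
\begin{equation}\label{eq:prod}
\E\Big(\prod_{i<k}p_i-\prod_{i<k}p'_i\Big)^2\le k^23^{2-k}\,\E(p_1-p_1')^2 .
\end{equation}

\subsection{Distributional fixed points}
Let $\TT$ be the random tree formula in which each variable has $\Po(d)$ child clauses and each clause has $k-1$ child variables. The sign $s_{av}$ of $v$ in $a$ is uniform, independently for all incidences. Depths and distances count clauses. Belief Propagation passes real \emph{fields} up the tree by the rule
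\begin{equation}\label{eq:BP}
p_x=\frac1{1+e^{s_{ax}h_x}},\qquad u_a=\prod_{x\text{ child of }a}p_x,\qquad g_a=-\ln(1-u_a),\qquad h_v=\sum_{a\text{ child of }v}s_{av}g_a .
\end{equation}
Thus $h_v$ is the log-odds of the value $+1$, and $p_x$ is the probability that the literal of $x$ in its parent clause $a$ is false. A random field $h$ is \emph{balanced} if $1/(1+e^{sh})$ is balanced for an independent uniform sign $s$.

\begin{lemma}\label{lem:contract}
Give the variables at depth $t$ i.i.d.\ pairs of balanced fields, independent of the first $t$ levels of $\TT$. The two resulting root fields $h,h'$ are balanced, and $\E\min\{(h-h')^2,1\}\le2^{-t}$.
\end{lemma}

\begin{proof}
Let $\phi(x)=\min\{x^2,1\}$. For independent uniform signs $s_a$ and real numbers $x_a$ we have $\E\phi(\sum s_ax_a)\le\sum\phi(x_a)$. Consider one step of~\eqref{eq:BP}. Since $\phi(g_a)\le4u_a^2$, we get $\E\phi(h_v)\le4d3^{1-k}\le1/3$. Since $(1/(1+e^h)-1/2)^2\le\phi(h)/4$, the output is balanced.

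Next, $\E\phi(h_v-h_v')\le d\,\E\phi(g_a-g_a')$. If $\min\{u_a,u_a'\}\le0.9$, then $\phi(g_a-g'_a)\le400(u_a-u'_a)^2$. Otherwise all children $x$ of $a$ have $p_x>0.9$. In that case we use $\phi(g_a-g_a')\le k\sum_x\phi(h_x-h_x')$, which holds because $|\partial g_a/\partial h_x|=u_a(1-p_x)/(1-u_a)\le1$. By~\eqref{eq:tail} and~\eqref{eq:prod},
\[
\E\phi(h_v-h'_v)\le401\,dk^23^{2-k}\,\E\phi(h_x-h_x'),
\]
and~\eqref{eq:small} completes the proof.
\end{proof}

\begin{lemma}\label{lem:nu}
With zero fields at depth $t$, each $h_v$ converges in probability as $t\to\infty$. The limits are symmetric and balanced and satisfy~\eqref{eq:BP}. The law $\nu_\alpha$ of $p=1/(1+e^{-h})$ at the root satisfies
\[
\E p^i\le\min\{1/3,2/i\}\quad(i\ge2),\qquad \E p^{-B}<\infty\quad(B>0).
\]
\end{lemma}

\begin{proof}
Zero fields at depth $t+s$ induce i.i.d.\ balanced fields at depth $t$. Hence the sequence is Cauchy in probability by Lemma~\ref{lem:contract}, and the first assertions follow. We have $u_a^2/(1-u_a)\le\frac{p_1}{1-p_1}\prod_{i=2}^{k-1}p_i^2$. So one step of the recursion gives
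\[
\E e^{h_v}=\exp\Big(\frac d2\,\E\frac{u_a^2}{1-u_a}\Big)\le\exp\Big(\frac d2\,3^{2-k}\,\E e^{h_x}\Big).
\]
By induction and Fatou's lemma, $\E e^h\le2$ in the limit. Since $p^i=e^hp^{i-1}(1-p)\le e^h/i$, the first bound follows.

If $\E e^{ch}<\infty$, then $\pr(g_a>L)\le\pr(1-p<e^{-L})^{k-1}=O(e^{-c(k-1)L})$. Thus $\E e^{2cg_a}<\infty$, and so $\E e^{2ch}<\infty$. Hence $h$ has all exponential moments, and $1/p=1+e^{-h}$ has all moments.
\end{proof}

From now on $h_v$ denotes the limiting field. Given $\TT$, let $\tau$ be the random solution of $\TT$ whose restriction to depth $t$ has probability proportional to $\exp(\frac12\sum_xh_x\tau_x)$, where $x$ ranges over depth $t$. These laws are consistent by~\eqref{eq:BP}. Retain each clause independently with probability $\theta$, and let $U_t^\theta$ be the warned sets of $(\TT,\tau)$ when only retained clauses send warnings.

\begin{lemma}\label{lem:tree}
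The root lies in $U^\theta_\infty$ with probability $\rho_\theta(\alpha)$. Moreover, $\rho_\theta(\alpha)$ is the maximum of $2\E[pr]$ over all fixed points of $\WP_{\alpha,\theta}$ with first marginal $\nu_\alpha$.
\end{lemma}

\begin{proof}
Given $\TT$, let $p$ be the probability that the root has value $+1$, and let $r_t$ be the conditional probability that it then lies in $U_t^\theta$. Only positive clauses can warn such a root. It satisfies these clauses, so their children are independent with fields $h_x$. A variable in the tail of its parent clause can be warned only by a child clause. By induction and sign symmetry, $(p,r_t)$ therefore has law $\WP^t_{\alpha,\theta}(\nu_\alpha\otimes\delta_1)$, and the root lies in $U_t^\theta$ with probability $2\E[pr_t]$.

The $r_t$ decrease, so their limit yields a fixed point. Since $\hat r$ is increasing in the $r_{ai}$, the iteration from $r=1$ dominates every fixed point with first marginal $\nu_\alpha$.
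\end{proof}

\section{Two alternative models}\label{sec:alt}

We compare $(\Phi,\sigma)$ with two simpler objects. The first comparison is global but one-sided. Let $\Phi_\theta$ retain each clause of $\Phi$ independently with probability $\theta$. Draw $\Po((1-\theta)\alpha n)$ new random $k$-clauses, and let $\Psi$ consist of those that $\sigma$ satisfies. Put $\Phi'=\Phi_\theta+\Psi$. For $\theta=0$ the pair $(\Phi',\sigma)$ is the \emph{planted model}.

\begin{lemma}\label{lem:dom}
Let $k\ge3$ and $\alpha>0$ be arbitrary. A property that is preserved by adding clauses satisfied by $\sigma$ is at least as likely for $(\Phi,\sigma)$ as for $(\Phi',\sigma)$.
\end{lemma}

\begin{proof}
Given $\sigma$ and $\Phi_\theta$, the remaining clauses of $\Phi$ have density proportional to $1/Z(\Phi_\theta+\,\cdot\,)$ with respect to the law of $\Psi$. This function is bounded and increasing, so the Harris inequality applies.
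\end{proof}

Adding such clauses can only enlarge $U_t$, the core and the set of $\ell$-frozen variables. The second comparison is local but exact.

\begin{proposition}\label{prop:local}
Fix $t$ and $q$, and choose $q$ independent uniform root variables in $\Phi$. Their depth-$t$ neighbourhoods labelled by $\sigma$, together with the marginals of the roots given $\Phi$, converge in distribution to the corresponding data of $q$ independent copies of $(\TT,\tau)$.
\end{proposition}

The case $q=2$ shows that the average over $V$ of a bounded function of the labelled neighbourhood converges in probability to its mean on the tree. This remains true if vertices carry additional independent marks. It also holds for functions bounded by a polynomial in the size of the neighbourhood, because that size has bounded moments.

\section{Local convergence: Proof of Proposition~\ref{prop:local}}\label{sec:local}

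For fixed $j\ge0$, let $\Phi^j$ be $\Phi$ together with $j$ independent random $(k-1)$-clauses. Let $\mu^j$ be the uniform measure on its solutions, and let $\mu^j(a)$ be the probability that the clause $a$ is satisfied.

Changing the number of $k$-clauses or its mean by $O(1)$ changes the law of $\Phi^j$ by $o(1)$ in total variation. We may therefore use the following \emph{cavity decomposition}. Removing a random variable $v$ and its clauses leaves a copy of $\Phi^j$ on $n-1$ variables. The clauses that contain $v$ positively and negatively, with $v$ deleted, form independent families $A^+,A^-$ of $\Po(d/2)$ random $(k-1)$-clauses. The solutions with $\sigma_v=\pm1$ correspond to the solutions of $\Phi^j+A^\mp$.

\subsection{Preliminary bounds}
Call a measure on $\{\pm1\}^V$ balanced if the probability it gives to a uniformly random literal being false is balanced.

\begin{lemma}\label{lem:entropy}
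For fixed $j$, \whp\ $\Phi^j$ is satisfiable and $\mu^j(\,\cdot\mid\mathcal A)$ is balanced for every event $\mathcal A$ with $\mu^j(\mathcal A)\ge1/n$.
\end{lemma}

\begin{proof}
Let $\Phi_*^j$ be the corresponding formula at density $\alpha_*=2^k\ln2-k$. Achlioptas and Peres~\cite{AP} proved that $\Phi^0_*$ is satisfiable \whp\ for large $k$. Suppose that $\Phi_*^j$ is satisfiable \whp, and let $b$ be the proportion of literals that are false in all its solutions. A random $\ell$-clause destroys all solutions with probability $b^\ell+o(1)$. An extra $k$-clause changes the law by $o(1)$, so $b\to0$ in probability. Hence $\Phi_*^{j+1}$ is satisfiable \whp

By induction this holds for all $j$. Given $\Phi^j$, the expected number of solutions of $\Phi_*^j$ is $Z(\Phi^j)\exp(-(\alpha_*-\alpha)2^{-k}n)$. It follows that $\ln Z(\Phi^j)\ge(\ln2-0.15)n$ \whp\ Then each measure in the statement has entropy at least $(\ln2-0.16)n$. Entropy is subadditive, and a Bernoulli$(p)$ variable has entropy at most $\ln 2-(2p-1)^2/2$. So a random literal has $\E(2p-1)^2\le0.32$, which gives $\E p^2\le0.33$.
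\end{proof}

\begin{lemma}\label{lem:tight}
For fixed $j$ and a random variable $v$,
\[
\chi_j:=\lim_{\eta\to0}\limsup_{n\to\infty}\pr\Big(\min_{s=\pm1}\mu^j(\sigma_v=s)<\eta\Big)=0 .
\]
\end{lemma}

\begin{proof}
Let $\chi=\sup_j\chi_j$ and $\eta<0.1$. If $\mu^j(a)<\eta$, then each literal of $a$ is true with probability less than $\eta$. By Lemma~\ref{lem:entropy} and~\eqref{eq:tail}, \whp\ at most a third of all literals have this property. For a random $(k-1)$-clause $a$ we obtain
\[
\lim_{\eta\to0}\limsup_{n\to\infty}\pr(\mu^j(a)<\eta)\le3^{2-k}\chi .
\]
In the cavity decomposition, both marginals of $v$ are at least $\min_\pm Z(\Phi^j+A^\pm)/(2Z(\Phi^j))$. Adding the clauses of $A^\pm$ one at a time writes $Z(\Phi^j+A^\pm)/Z(\Phi^j)$ as a product whose $i$th factor is distributed as $\mu^{j+i-1}(a)$. If $|A^+|,|A^-|\le L$ and all factors are at least $\eta$, then both marginals are at least $\eta^L/2$. A union bound, followed by $n\to\infty$, $\eta\to0$ and $L\to\infty$, gives $\chi_j\le d3^{2-k}\chi$. Hence $\chi=0$ by~\eqref{eq:small}.
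\end{proof}

\subsection{Asymptotic independence}

\begin{lemma}\label{lem:indep}
For fixed $j$ and $M$, the joint law under $\mu^j$ of $M$ random variables is \whp\ within total variation distance $o(1)$ of the product of its marginals.
\end{lemma}

\begin{proof}
Put $H^2(\pi,\pi')=\sum_s(\sqrt{\pi(s)}-\sqrt{\pi'(s)})^2$. Let $v$ and the entries of $W=(w_1,\dots,w_M)$ be independent uniform variables, and let $a$ be a random $(k-1)$-clause. Define
\begin{align*}
D_{j,M}&=\limsup_{n\to\infty}\E H^2\big(\mu^j(\sigma_W\in\cdot\mid\sigma_v=1),\ \mu^j(\sigma_W\in\cdot\mid\sigma_v=-1)\big),\\
C_{j,M}&=\limsup_{n\to\infty}\E H^2\big(\mu^j(\sigma_W\in\cdot\mid a),\ \mu^j(\sigma_W\in\cdot)\big).
\end{align*}
These laws exist \whp\ by the previous lemmas; where they do not, use the uniform law. Let $D,C\le2$ be the suprema over $j$ and $M$. We show that
\begin{equation}\label{eq:DC}
D\le dC,\qquad C\le802\,k^23^{2-k}D .
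\end{equation}
Then $D=0$ by~\eqref{eq:small}. Thus $\sigma_v$ is asymptotically independent of $\sigma_W$, and the lemma follows by induction on $M$.

\emph{The first inequality.} Use the cavity decomposition and condition on the smaller formula and on $W$. Let $F(A)$ be the entrywise square root of the law of $\sigma_W$ for the formula $\Phi^j+A$. The Poincar\'e inequality, applied to each entry, gives
\[
\E\|F(A^+)-F(A^-)\|_2^2=2\sum_s\Var F_s\le d\,\E\|F(A^++a)-F(A^+)\|_2^2 .
\]
Given $|A^+|=i$, the formula $\Phi^j+A^+$ is a copy of $\Phi^{j+i}$. Hence $D_{j,M}\le dC$.

\emph{The second inequality.} Lengthening $W$ can only increase the distance in $C_{j,M}$. We may therefore take $M$ uniform in $\{M_0,\dots,2M_0-1\}$, and ignore errors that vanish as $n\to\infty$ and then $M_0\to\infty$. We may also draw the literals of $a$ independently.

Let $\pi$ be the law of $s=\sigma_W$. Write $\av{\cdot}$ and $\Var_\pi$ for mean and variance under $\pi$, and put $\pi_f=f\pi/\av f$ for $f\ge0$. Let $p_i(s)$ be the probability that the $i$th literal of $a$ is false given $s$. Put $x_i=1-p_i$ and $u=\prod_ip_i$.

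Let $e_M\in[0,\ln2]$ be the mean conditional entropy of $\sigma_v$ given $\sigma_W$, which decreases in $M$. Given $\sigma_W$, the joint law of the variables of $a$ has mean relative entropy $\sum_{i<k}(e_M-e_{M+i-1})$ from the product of its marginals. The average of this over $M$ is at most $k^2/M_0$. By Pinsker's inequality, $\E\av{|\mu^j(a\mid s)-(1-u)|}$ is negligible. Moreover $1/\mu^j(a)$ is bounded in probability by Lemma~\ref{lem:tight}. So it suffices to bound $\E H^2(\pi_{1-u},\pi)$.

Put $R(f)=\Var_\pi(\sqrt f)/\av f$. With $b=\av{\sqrt f}/\av f^{1/2}$ we have $R(f)=1-b^2$ and $H^2(\pi_f,\pi)=2(1-b)$, whence
\[
R(f)\le H^2(\pi_f,\pi)\le2R(f).
\]
Let $H_i^2=H^2(\pi_{x_i},\pi_{p_i})$, so that $\limsup_n\E H_i^2\le D$. Since $\pi$ is a mixture of $\pi_{x_i}$ and $\pi_{p_i}$, convexity gives $R(x_i)\le H_i^2$. In particular $\Var_\pi(p_i)\le4\Var_\pi(\sqrt{x_i})\le4H_i^2$.

If $\av u\le0.9$, then $\Var_\pi(\sqrt{1-u})\le10\Var_\pi(u)$, and so $R(1-u)\le100\Var_\pi(u)$. Write $\Var_\pi(u)$ as half the mean of $(u(s)-u(s'))^2$ over independent $s,s'$. The values $s$ with $\pi(s)<1/n$ have total mass $o(1)$. For all others, Lemma~\ref{lem:entropy} lets us apply~\eqref{eq:prod} to the average over the literals. Hence
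\[
\E\Var_\pi(u)\le k^23^{2-k}\,\E\Var_\pi(p_1)+o(1)\le4k^23^{2-k}\,\E H_1^2+o(1).
\]

If $\av u>0.9$, then $\av{p_i}>0.9$ for all $i$. The function $\sqrt{1-u}$ is $1$-Lipschitz in each $\sqrt{x_i}$, and $\av{1-u}\ge\av{x_i}$. Therefore $R(1-u)\le k\sum_iR(x_i)\le k\sum_iH_i^2$. Apply~\eqref{eq:tail} to the $k-2$ literals other than the $i$th. This shows that the present case contributes at most $k^23^{2-k}\E H_1^2+o(1)$ to $\E R(1-u)$. Adding the two cases proves~\eqref{eq:DC}.
\end{proof}

\subsection{Final steps}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Expose the neighbourhoods to a fixed depth $t'>t$. W.h.p.\ they are disjoint trees, and they converge to independent truncated copies of $\TT$. Delete the variables at depth less than $t'$ and all their clauses. What remains is a random formula on the other variables, in which the variables at depth $t'$ form a uniformly random tuple.

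Given that formula, the fields of this tuple are asymptotically i.i.d. By Lemmas~\ref{lem:entropy} and~\ref{lem:tight} they are balanced and bounded in probability; the $o(n)$ infinite fields can be replaced by zero. By Lemma~\ref{lem:indep}, each assignment of the tuple has $1+o(1)$ times its probability under the product measure, \whp\ Hence the law of $\sigma$ on the exposed trees is within $o(1)$ of the product of the tree measures with these boundary fields. By Lemma~\ref{lem:contract}, the fields that they induce at depth at most $t$ converge in probability to the limiting fields as $t'\to\infty$.
\end{proof}

We will also need to know that few clauses have a large effect on $Z$.

\begin{lemma}\label{lem:heavy}
For every $B$ and all sufficiently large $K$, \whp\ at most $K^{-B}n$ clauses $a$ of $\Phi$ satisfy $Z(\Phi-a)>KZ(\Phi)$.
\end{lemma}

\begin{proof}
By the Mecke formula, the $q$th factorial moment of their number is $(\alpha n)^q$ times the probability that $q$ additional random clauses all have this property in the enlarged formula. By Lemmas~\ref{lem:tight} and~\ref{lem:indep}, up to an event of probability $o(1)$ this forces the first literal of each to be true with $\mu^0$-probability at most $2/K$. Let $\varepsilon=\nu_\alpha((0,2/K])$. By Proposition~\ref{prop:local} the factorial moment is at most $(\alpha n)^q(\varepsilon^q+o(1))$. Lemma~\ref{lem:nu} gives $\alpha\varepsilon\le K^{-B}/2$ for large $K$. Now apply Markov's inequality and let $q\to\infty$.
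\end{proof}

\section{Monotonicity: The threshold on the tree}\label{sec:mono}

The aim of this section is the following strict form of monotonicity.

\begin{proposition}\label{prop:mono}
If $\alpha'<\alpha\le\alpha_0$ and $\rho(\alpha')>0$, then $\rho_\theta(\alpha)\ge\rho(\alpha')$ for some $\theta<1$.
\end{proposition}

We compare laws through their moments. For a law $Q$ with first marginal $\nu_\alpha$, let $(\hat p,\hat r)$ have law $\WP_{\alpha,1}(Q)$ and put, for $j\ge1$,
\[
m_j=\E p^j,\qquad b_j=\E[p^jr],\qquad \Lambda=\frac d2b_1^{k-1}=\gamma(2b_1)^{k-1},\qquad y_j=e^{\Lambda}\,\E[\hat p^j(1-\hat r)].
\]
Note that $m_1=1/2$ and $\Lambda\le k/7$. Let $\|\cdot\|$ be the supremum norm on sequences, and let $\kappa=0.8^k$.

\begin{lemma}\label{lem:lip}
For any two such pairs $(\alpha,Q)$ and $(\alpha',Q')$ with $\alpha,\alpha'\in[0,\alpha_0]$,
\[
\|y-y'\|\le\kappa\big(|\gamma-\gamma'|+\|m-m'\|+\|b-b'\|\big).
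\]
\end{lemma}

\begin{proof}
The clauses in~\eqref{eq:op} form a Poisson process of points $(\pm,u,\omega)$. Interpolate linearly from the intensity for $(\alpha',Q')$ at $t=0$ to that for $(\alpha,Q)$ at $t=1$. Let $z(t)=\E_t[\hat p^j(1-\hat r)]$. Adding a positive point turns $\hat p^j(1-\hat r)$ into $(1-\hat r)(1-\omega)\psi_+(u)$, and adding a negative point turns it into $(1-\hat r)\psi_-(u)$, where
\[
\psi_+(u)=\Big(\frac{\hat p}{1-(1-\hat p)u}\Big)^j,\qquad\psi_-(u)=\Big(\frac{\hat p(1-u)}{1-\hat pu}\Big)^j .
\]
Both functions are analytic and bounded by $1$ on the complex unit disc. For $\psi_-$ the bound is equivalent to $2\hat p\operatorname{Re}u\le1+\hat p$. So their Taylor coefficients satisfy $|c_i^\pm|\le1$. Moreover $c_0^\pm=\hat p^j$ and $c_1^++c_1^-=0$.

For $(\alpha,Q)$, the integrals of $u^i$ and $u^i\omega$ over the points of one sign are $\frac d2m_i^{k-1}$ and $\frac d2b_{i+1}^{k-1}$. Insert the Taylor series in the perturbation formula. The terms $c_1^\pm u$ cancel, and the term $-c_0^+\omega$ contributes $-(\Lambda-\Lambda')z(t)$. Thus
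\[
\Big|\frac{\mathrm dz}{\mathrm dt}+(\Lambda-\Lambda')z(t)\Big|\le\sum_{i\ge2}\Big(\big|dm_i^{k-1}-d'(m_i')^{k-1}\big|+\big|db_i^{k-1}-d'(b_i')^{k-1}\big|\Big).
\]
By Lemma~\ref{lem:nu}, all moments on the right are at most $\min\{1/3,2/i\}$, which also justifies the termwise integration. Since $\sum_{i\ge2}\min\{1/3,2/i\}^{k-2}=O(3^{-k})$, the right side is
\[
O\big(k^2(2/3)^k\big)\big(|\gamma-\gamma'|+\|m-m'\|+\|b-b'\|\big).
\]
Multiply by $e^{(1-t)\Lambda'+t\Lambda}\le e^{k/7}$ and integrate over $t$. The claim follows because $2e^{1/7}/3<0.8$.
\end{proof}

Taking $r=0$ in both laws gives $y=m$ and $y'=m'$. Taking instead $\alpha'=0$ gives $y_1'=1/2$. Hence
\begin{equation}\label{eq:conseq}
\|m-m'\|\le2\kappa|\gamma-\gamma'|,\qquad|y_1-1/2|\le k\kappa .
\end{equation}

\begin{corollary}\label{cor:location}
If $\rho=\rho(\alpha)>0$, then $\rho>0.9$ and $\rho^{k-1}\ge1/k$. Moreover, $(1-0.9^k)\gamma_k\le k2^{-k}\ar\le\gamma_k$.
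\end{corollary}

\begin{proof}
Take the fixed point with $2b_1=\rho$ from Lemma~\ref{lem:tree}. Then $\rho\le2\E r\le2\Lambda=2\gamma\rho^{k-1}$. So $\rho^{k-2}\ge3.5/k$, which proves the first statement.

Next, $y_1=e^\Lambda(1-\rho)/2$, so~\eqref{eq:conseq} gives $1-e^{-\Lambda}\ge\rho-2k\kappa\ge(1-3k\kappa)\rho$. Therefore $\gamma=\Lambda/\rho^{k-1}\ge(1-3k^2\kappa)\gamma_k$. This proves the lower bound on $\ar$.

In the planted model each variable is the head of $\Po(\gamma)$ clauses with uniformly random tails. There $|U_t|/n$ converges to the $t$th iterate of $x\mapsto1-\exp(-\gamma x^{k-1})$ started at $1$. If $\gamma>\gamma_k$, this map has a positive fixed point. Lemma~\ref{lem:dom}, Proposition~\ref{prop:local} and Lemma~\ref{lem:tree} then give $\rho(\alpha)>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mono}]
Let $Q'$ be the fixed point of $\WP_{\alpha',1}$ with $2b_1'=\rho(\alpha')\in(0,1)$. Extend $\WP_{\alpha,\theta}$ to $\theta\in[1,2]$ by setting $\hat r=1-(2-\theta)\prod_{a\in A^+}(1-\omega_a)$.

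Let $\mathcal K$ be the set of laws with first marginal $\nu_\alpha$ and $b_1=b_1'$. It is non-empty, convex and weakly compact. For $Q\in\mathcal K$, the mean $2\E[\hat p\hat r]$ increases strictly and continuously from $0$ to $1$ as $\theta$ runs through $[0,2]$. So there is a unique $\theta(Q)$ with $\WP_{\alpha,\theta(Q)}(Q)\in\mathcal K$. The operator is jointly continuous in $(\theta,Q)$, so the resulting map on $\mathcal K$ is continuous. By the Schauder--Tychonoff theorem it has a fixed point $Q$. If $\theta=\theta(Q)<1$, we are done by Lemma~\ref{lem:tree}.

Suppose that $\theta\ge1$. Put $\Delta=\gamma-\gamma'>0$ and $c=(2-\theta)e^{\Lambda'-\Lambda}$. Corollary~\ref{cor:location} gives $\Lambda-\Lambda'\ge\Delta/k$, so
\begin{equation}\label{eq:gain}
1-c\ge\Delta/(2k).
\end{equation}
The two fixed point equations give
\[
b_j=m_j-ce^{-\Lambda'}y_j,\qquad b'_j=m'_j-e^{-\Lambda'}y'_j .
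\]
In particular $cy_1=y_1'$. Let $\Gamma=\Delta+\|m-m'\|+\|b-b'\|$. By Lemma~\ref{lem:lip} and~\eqref{eq:conseq}, we have $1-c=(y_1-y_1')/y_1\le4\kappa\Gamma$. Since $y_j'\le y_1'\le1$, it follows that $|cy_j-y_j'|\le5\kappa\Gamma$ for all $j$. Thus $\|b-b'\|\le2\kappa\Delta+5\kappa\Gamma$, which yields $\Gamma\le2\Delta$. We conclude that $1-c\le8\kappa\Delta$, contrary to~\eqref{eq:gain}.
\end{proof}

\section{Subcriticality: The spread of changes}\label{sec:sub}

Fix $\alpha$. Call $\theta\in(0,1)$ \emph{regular} if $\rho_\theta=\rho_\theta(\alpha)$ is positive and has a finite derivative $\rho_\theta'$ with respect to $\theta$. Fix a regular $\theta$, and recall the formula $\Phi'=\Phi_\theta+\Psi$ from Section~\ref{sec:alt}.

Let $t$ and $L_0$ be large constants, and let $U$ be the set $U_t$ of the pair $(\Phi_\theta,\sigma)$. A clause of $\Phi'$ is \emph{live} if it has a head and all its variables lie in $U$. A variable $v\in U$ is an \emph{orphan} if it heads no live clause of $\Phi_\theta$. Otherwise it is \emph{single} or \emph{double}, according to whether it heads exactly one or at least two live clauses of $\Phi'$.

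A \emph{chain} of length $L\ge0$ is a sequence of distinct variables $w_0,\dots,w_L\in U$ such that, for each $i<L$, the variable $w_i$ is single and $w_{i+1}$ lies in the tail of its live clause. Changes can travel along it from $w_L$ to $w_0$. Let $N(w)$ be the set of last variables of chains of length less than $L_0$ that start at $w$. For $X\subseteq U$ put
\[
\cl(X)=\{w\in U:\ N(w)\cap X\ne\emptyset,\text{ or a chain of length $L_0$ starts at }w\}.
\]
Let $E_0$ consist of the orphans and of the variables on chains of length less than $L_0$ that close up, meaning that $w_L$ is single and has $w_0$ in the tail of its live clause.

\begin{lemma}\label{lem:chains}
There are $A\ge1$ and $c\in(0,1]$, depending only on $k,\alpha,\theta$, with the following property. For every $\xi\in(0,\rho_\theta/2)$ one can choose $L_0$ and $t$ such that \whp
\begin{enumerate}
\item[(a)] $|U|\ge(\rho_\theta-\xi)n$ and $|E_0|\le\xi n/2$;
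\item[(b)] $\sum_{w\in U}|N(w)|\le An$;
\item[(c)] $|\cl(X)|\le Ax^cn$ whenever $\xi\le x\le1$ and $|X|\le xn$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orphans form the set $U_t\setminus U_{t+1}$ of $(\Phi_\theta,\sigma)$, and $\Phi$ has $o(n)$ short cycles. So (a) follows from Proposition~\ref{prop:local} for large $t$.

On the tree, call a retained clause \emph{pivotal} if the root lies in $U_\infty^\theta$ but no longer does so when this clause stops sending warnings. Let $P$ be the number of pivotal clauses. Discarding each retained clause with probability $s$ shows that
\[
\rho_\theta-\rho_{(1-s)\theta}\ge\E[1-(1-s)^P].
\]
Dividing by $s$ and applying Fatou's lemma gives $\E P\le\theta\rho_\theta'$.

Define chains on the tree using $U^\theta_\infty$ and the retained clauses only. Every clause along a chain from the root is pivotal, and a chain is determined by its last clause and last variable. So the expected number of such chains of any length $L\ge1$ is at most $k\theta\rho_\theta'$. By dominated convergence, for fixed $L_0$ and large $t$ the same holds for all $L\le L_0$ with $U_t^\theta$ in place of $U_\infty^\theta$, up to an additive error $1/2$.

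Now take $\Psi$ into account. Given $(\Phi_\theta,\sigma)$, the variables of $U$ head independent Poisson numbers of live clauses of $\Psi$, with mean $(1-\theta)\gamma(|U|/n)^{k-1}+o(1)$. As $|U|\ge\rho_\theta n/2$ \whp, each of them heads one with probability at least some $\eta=\eta(k,\alpha,\theta)\in(0,1)$. Such a variable is not single. Comparing with independent marks of probability $\eta$ and applying Proposition~\ref{prop:local}, we find that \whp
\begin{equation}\label{eq:chains}
\#\{\text{chains of length }L\}\le(k\theta\rho'_\theta+1)(1-\eta)^Ln\qquad(0\le L\le L_0).
\end{equation}
Summing over $L$ gives (b).

Let $\mathcal B(v,L)$ be the set of variables within distance $L$ of $v$ in $\Phi$. There is $C=C(k,\alpha)\ge e$ such that \whp\ $\sum_v|\mathcal B(v,L)|^2\le C^Ln$ for all $L\le L_0$. For any such $L$, a variable in $\cl(X)$ either starts a chain of length $L$ or lies within distance $L$ of $X$. By~\eqref{eq:chains} and Cauchy--Schwarz,
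\[
|\cl(X)|/n\le(k\theta\rho'_\theta+1)(1-\eta)^L+(xC^L)^{1/2}.
\]
Take $L_0\ge\ln(1/\xi)$ and $L=\lfloor\ln(1/x)/(2\ln C)\rfloor$ to obtain (c).
\end{proof}

\section{Applying subcriticality: Proof of Theorems~\ref{thm:main} and~\ref{thm:fraction}}\label{sec:apply}

We keep the notation of Section~\ref{sec:sub}. The main step is the following.

\begin{proposition}\label{prop:frozen}
Let $\theta$ be regular and $\delta>0$. There is $\beta>0$ such that \whp\ at least $(\rho_\theta-\delta)n$ variables of $(\Phi,\sigma)$ belong to the core and are $\beta n$-frozen.
\end{proposition}

\subsection{Resampling tails}
For each double variable \emph{select} the first two live clauses that it heads. Write $(a_i)_{i\in I}$ for the selected clauses and $T_i$ for their tails. Let $\cF$ record $U$, $I$ and all of $\sigma,\Phi,\Phi_\theta,\Psi$ except these tails.

Replace each $T_i$ by any $(k-1)$-subset of $U$ that avoids the head of $a_i$, with the signs that $\sigma$ falsifies. The sets $U_1,\dots,U_t$ of $(\Phi_\theta,\sigma)$ do not change, by induction, because the old and new tails lie in all of them. Nor do $I$, the classification of variables or the chains change. Consequently $E_0$, $N$ and $\cl$ are determined by $\cF$. Given $\cF$, the tails have density proportional to $1/Z(\Phi)$ with respect to independent uniform tails.

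\begin{lemma}\label{lem:flag}
Fix $B$ and let $K$ be sufficiently large, independently of $t$. One can \emph{flag} some elements of $I$ so that \whp\ at most $K^{-B}n$ are flagged, and so that for all $J\subseteq I$ and all possible tails $(t_i)_{i\in J}$,
\[
\pr\big(T_i=t_i\text{ and $i$ is not flagged, for all }i\in J\ \big|\ \cF\big)\le\bigg(2K\Big/\binom{|U|-1}{k-1}\bigg)^{|J|}.
\]
\end{lemma}

\begin{proof}
All densities and integrals refer to the uniform law of a tail. Let $f_i$ be the density of $T_i$ given $\cF$ and all other tails. If $a_i$ belongs to $\Psi$, then $f_i=1$. Otherwise every choice of tail has weight at least $1/Z(\Phi-a_i)$, so $f_i(T_i)\le Z(\Phi-a_i)/Z(\Phi)$. Let $Y\le2n$ count the $i$ with $f_i(T_i)>K$, and put $\varepsilon=K^{-B-1}$. By Lemma~\ref{lem:heavy}, $Y\le\varepsilon n$ \whp

List $I$ in uniformly random order $i_1,i_2,\dots$. Let $\cF_s$ record $\cF$, the first $s$ indices and their tails. Let $\bar f_s$ be the density of $T_{i_s}$ given $\cF_{s-1}$ and $i_s$. Flag $i_s$ if $\bar f_s(T_{i_s})>2K$. The displayed bound follows from the chain rule, conditionally on the order.

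The function $\bar f_s$ is the conditional expectation of the function $f_{i_s}$. Moreover $x\mathbf 1\{x>2K\}\le2(x-K)_+$. Jensen's inequality therefore gives
\[
\pr(i_s\text{ is flagged}\mid\cF_{s-1})\le2\,\E\Big[\int(f_{i_s}-K)_+\ \Big|\ \cF_{s-1}\Big]\le2\,\pr\big(f_{i_s}(T_{i_s})>K\mid\cF_{s-1}\big)\le\frac{2\,\E[Y\mid\cF_{s-1}]}{|I|-s+1}.
\]
By Doob's inequality, \whp\ $\E[Y\mid\cF_s]\le2\varepsilon n$ for all $s$. The conditional probabilities then sum to at most $\sum_{j\le2n}\min\{1,4\varepsilon n/j\}=O(\varepsilon\ln(1/\varepsilon))n$. By Azuma's inequality, the number of flags is \whp\ within $o(n)$ of their sum.
\end{proof}

\subsection{Flippable sets}
Call $S\subseteq U$ \emph{flippable} if every live clause with head in $S$ has a tail that meets $S$. Unions of flippable sets are flippable.

\begin{lemma}\label{lem:gap}
For every $\delta>0$ there are $\beta\in(0,\delta/2)$ and $t$ such that \whp\ $|U|\ge(\rho_\theta-\delta/2)n$ and no flippable set has size in $[\beta n,2\beta n]$.
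\end{lemma}

\begin{proof}
Take $A$ and $c$ from Lemma~\ref{lem:chains}. For a large $K$, put $K'=5kK/\rho_\theta$ and $M=2AK'$. Define $\beta,\zeta,\xi,q$ by
\[
M^2(3\beta)^c=\frac12,\qquad M(2\zeta)^c=\frac\beta2,\qquad\xi=\zeta^2,\qquad q=\Big\lfloor\frac{\zeta n}{\log_2(2/\beta)}\Big\rfloor .
\]
Then $\xi\le\zeta\le\beta<\delta/2$ for large $K$, and $\xi/2\ge K^{-B}$ for some $B$ that does not depend on $K$. Fix $K$ large enough for Lemma~\ref{lem:flag} with this $B$. Then choose $L_0$ and $t$ by Lemma~\ref{lem:chains}.

Let $E^*$ consist of $E_0$ and the heads of flagged clauses. W.h.p.\ $|E^*|\le\xi n$. Condition on an outcome of $\cF$ that satisfies (a)--(c), and fix $E\subseteq U$ with $|E|\le\xi n$. Let $P_E$ be the conditional probability that $E^*=E$ and that there is a flippable set $S$ with $\beta n\le|S|\le2\beta n$. We claim that
\begin{equation}\label{eq:PE}
P_E\le4\cdot2^{-q}.
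\end{equation}
There are at most $(e/\xi)^{\xi n}=o(2^q)$ choices of $E$ if $K$ is large, so~\eqref{eq:PE} proves the lemma.

Suppose that this event occurs. For any $w_1,\dots,w_q\in S$ we run the following exploration. Start with $X=\emptyset$ and with the queue $\{w_1\},\dots,\{w_q\}$. Every set in the queue will meet $S$. While the queue is non-empty, remove its first set $T$ and take one of two steps.
\begin{itemize}
\item \emph{Closing step.} If $T$ meets $\cl(E\cup X)$, do nothing further.
\item \emph{Opening step.} Otherwise pick $w\in T\cap S$ and a double variable $v\in(N(w)\cap S)\setminus(E\cup X)$. Add $v$ to $X$, and append the tails of its two selected clauses to the queue.
\end{itemize}
To see that $v$ exists, start at $w$. As long as the current variable is single, move to a variable of $S$ in the tail of its live clause. Since $w\notin\cl(E\cup X)$, this walk cannot meet $E\cup X$, repeat a variable or last for $L_0$ steps. It therefore stops at a suitable $v$.

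If there are $m$ opening steps, then $m\le|S|\le2\beta n$, and there are $m+q$ closing steps. The \emph{record} of an exploration lists the sets $T$, the types of the steps and the pairs $(w,v)$. Its $2m$ tails belong to distinct unflagged clauses. Give a record a factor $1/n$ for each $w_i$ and a factor $2K/\binom{|U|-1}{k-1}$ for each tail. On our event at least $(\beta n)^q$ tuples $(w_i)$ have a record. So by Lemma~\ref{lem:flag}, $\beta^qP_E$ is at most the total weight of all possible records.

Fix $m$ and one of the at most $2^{2m+q}$ sequences of step types. Sum over the sets $T$ in the order in which they leave the queue. The values of $T$ that contain a given variable have total weight at most $K'/n$. By (b), an opening step contributes at most $AK'$. By (c), a closing step contributes at most $AK'x_m^c$, where $x_m=\xi+m/n\le3\beta$. Hence
\[
\beta^qP_E\le\sum_{m\le2\beta n}(M^2x_m^c)^m(Mx_m^c)^q\le\sum_{m\le\zeta n}2^{-m}(\beta/2)^q+\sum_{m>\zeta n}2^{-m}\le4(\beta/2)^q .
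\]
This proves~\eqref{eq:PE}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frozen}]
By Lemma~\ref{lem:dom} it suffices to consider $(\Phi',\sigma)$. Assume the conclusion of Lemma~\ref{lem:gap}, and let $S^*$ be the union of all flippable sets of size less than $\beta n$. Forming this union one set at a time shows that $|S^*|<\beta n$.

For any solution of $\Phi'$, the variables of $U$ on which it differs from $\sigma$ form a flippable set. Along a sequence of solutions with steps of size at most $\beta n$, the size of this set cannot cross $[\beta n,2\beta n]$. So the set stays inside $S^*$, and all variables in $U\setminus S^*$ are $\beta n$-frozen.

Similarly, list the variables outside the core of $(\Phi',\sigma)$ in the order in which they cease to be warned. Each initial segment of this list meets $U$ in a flippable set. Hence $U\setminus S^*$ lies in the core. Finally, $|U\setminus S^*|\ge(\rho_\theta-\delta)n$.
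\end{proof}

The same argument covers densities beyond $\alpha_0$.

\begin{corollary}\label{cor:planted}
Let $k\ge3$ and $\gamma>\gamma_k$ be arbitrary, and let $\bar\rho$ be the largest root of $x=1-\exp(-\gamma x^{k-1})$. For every $\delta>0$ there is $\beta>0$ such that \whp\ at least $(\bar\rho-\delta)n$ variables of $(\Phi,\sigma)$ are $\beta n$-frozen.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:dom} we may replace $(\Phi,\sigma)$ by the planted model. The proof of Proposition~\ref{prop:frozen} used the restrictions on $k$ and $\alpha$ only through the local limit and Lemma~\ref{lem:heavy}. In the planted model the selected tails are independent and uniform given $\cF$, so no flags are needed. The local limit is a Galton--Watson tree, on which $\rho_\theta$ is the largest root of $x=1-\exp(-\theta\gamma x^{k-1})$. As $x/(1-e^{-x})^{k-1}$ is strictly increasing beyond its minimum, this root tends to $\bar\rho$ as $\theta\uparrow1$. Apply the proposition with a regular $\theta$ close to $1$.
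\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:fraction}]
Since $\rho_\theta$ is non-decreasing in $\theta$, Proposition~\ref{prop:mono} shows that $\rho$ is non-decreasing.

For (i) we may assume that $\rho(\alpha-)>\delta$. Choose $\alpha'<\alpha$ with $\rho(\alpha')\ge\rho(\alpha-)-\delta/2$. By Proposition~\ref{prop:mono}, $\rho_\theta(\alpha)\ge\rho(\alpha')$ for all $\theta$ close to $1$. Almost all of these $\theta$ are regular, because monotone functions are differentiable almost everywhere. Now apply Proposition~\ref{prop:frozen} with $\delta/2$.

The bound on $|U_t|$ in (ii) follows from Proposition~\ref{prop:local} and Lemma~\ref{lem:tree}. All but $o(n)$ variables have an acyclic neighbourhood of depth $t$. Let $v\notin U_t$ be one of them. In the tail of each clause headed by $v$, choose a variable outside $U_{t-1}$ as a child of $v$. Continue recursively to obtain a finite tree of variables, and flip them one at a time, children before parents.

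Consider a clause containing $x$ at the moment when $x$ is flipped. If it is headed by $x$, it is satisfied by a flipped child. If it joins $x$ to its parent, the literal of $x$ becomes true. Any other clause contains no further variable of the tree and is not headed by $x$, so it stays satisfied. Thus $v$ is not $1$-frozen.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bounds on $\ar$ are in Corollary~\ref{cor:location}. If $\alpha<\ar$, then $\rho(\alpha)=0$. By Theorem~\ref{thm:fraction}(ii), the core and the set of $1$-frozen variables have size $o(n)$ \whp\ A core of size $s$ contains at least $s$ clauses. For small $\delta>0$, the expected number of sets of $1\le s\le\delta n$ variables that contain $s$ clauses is at most
\[
\sum_{1\le s\le\delta n}\binom ns\frac{(\alpha n(s/n)^k)^s}{s!}\le\sum_{1\le s\le\delta n}\big(e^2\alpha(s/n)^{k-2}\big)^s=o(1).
\]
So the core is empty \whp, which proves (i).

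If $\ar<\alpha\le\alpha_0$, then $\rho(\alpha-)>0.9$ by monotonicity and Corollary~\ref{cor:location}, and (ii) follows from Theorem~\ref{thm:fraction}(i). If $\alpha>\alpha_0$, then $\gamma>k/7$. Hence $\bar\rho>0.9$ for large $k$, and Corollary~\ref{cor:planted} applies.
\end{proof}

\section{Concluding remarks}

We have not proved that $\rho$ is continuous on $(\ar,\alpha_0]$, although we expect it to be. This would remove the countable exceptional set from the formula for the number of frozen variables. It has no bearing on Theorem~\ref{thm:main}.

We also made no attempt to optimise the constant in $\alpha_0$ or the lower bound on $k$. For the smallest clause lengths the cavity method predicts that typical solutions do not freeze before replica symmetry breaks~\cite{MRS}, so the recursion~\eqref{eq:op} should not describe them. Sections~\ref{sec:sub} and~\ref{sec:apply} may still be useful there, since the proof of Proposition~\ref{prop:frozen} needs only a local limit and the tail bound of Lemma~\ref{lem:heavy}.

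\end{document}
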